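\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\e{{\varepsilon}}
\def\a{{\bf a}}
\def\b{{\bf b}}
\newcommand{\Sys}{\mathfrak{S}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tZ}{\widetilde{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title[Systolic volume of connected sums]{Systolic volume of connected sums and of their multiples}
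\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $m\geq3$, the systolic volume of the connected sum of $k$ copies of an orientable manifold is $O(k/\ln^2k)$. This is the exact order of growth whenever the fundamental class does not come from real projective spaces. We also give a single estimate covering both connected sums and multiple classes, and we compare the systolic volume of any homology class with its integral simplicial norm, with optimal logarithmic factors on both sides.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $m\geq3$, groups are finitely presentable, and manifolds are closed, connected and oriented. Consider a class $\a\in H_m(G,\Z)$. A {\it geometric cycle} representing $\a$ is a map $f:X\to K(G,1)$, defined on an oriented $m$-pseudomanifold, with $f_*[X]=\a$. We say that $f$ {\it kills} a loop if the image of this loop is contractible. For a polyhedral metric $g$ on $X$, let $\sys_f(X,g)$ be the length of the shortest loop which $f$ does not kill. Gromov \cite[Section 6]{Gro83} attached the following invariant to $\a$.

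\begin{definition*}
The systolic volume $\Sys(G,\a)$ is the infimum of $\vol(X,g)/\sys_f(X,g)^m$ over all geometric cycles representing $\a$ and all polyhedral metrics on them.
\end{definition*}

The systolic volume $\Sys(M)$ of a manifold is the same infimum, restricted to $X=M$ and its classifying map. It equals $\Sys(\pi_1M,\a)$, where $\a$ is the image of $[M]$; see \cite{Bab06,Bru08} or \cite[Theorem I]{BB15}.

Babenko and Balacheff \cite{BB15} proved that the connected sum of $k$ copies of a pseudomanifold has systolic volume $O(k/\ln k)$. From this they derived their Theorem III, the bound $\Sys(G,k\a)=O(k/\ln k)$. For multiple classes, Babenko and Sabourau \cite{BS} later obtained $O(k/\ln^mk)$. This is optimal when the simplicial volume $\|\a\|_\Delta$ is positive, by \cite[6.4.D$'$]{Gro83}. For connected sums the growth rate is $k/\ln^2k$ in dimension two \cite{Gro83,BS94}, and its determination in higher dimensions is stated as an open problem in \cite{BB05}. When $M$ is essential, that is when $\a\neq0$, the best estimates we know of are
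$$
c\,\frac{k}{\exp(C\sqrt{\ln k})}\leq\Sys(\#_kM)\leq C\,\frac{k}{\ln(1+k)}.
$$
The lower bound is due to Sabourau \cite{Sab07}. Gromov's inequality improves it to $c\,k/\ln^m(1+k)$ if $\|M\|_\Delta>0$. We show that the correct exponent of the logarithm is $2$ in every dimension, with one possible family of exceptions.

\begin{definition*}
A class in $H_m(G,\Z)$ is projective if it lies in the subgroup generated by the images of the maps $H_m(\Z_2,\Z)\to H_m(G,\Z)$ induced by homomorphisms $\Z_2\to G$.
\end{definition*}

\begin{maintheorem}\label{th:sums}
Let $M$ be an $m$-manifold and let $\a\in H_m(\pi_1M,\Z)$ be the image of its fundamental class. For every $k\geq1$,
$$
\Sys(\#_kM)\leq C(M)\,\frac{k}{\ln^2(1+k)}.
$$
If $\a$ is not projective, then
$$
\Sys(\#_kM)\geq c_m\,\frac{k}{\ln^2(1+k)},
$$
where $c_m>0$ depends only on $m$. If $\a$ is projective and nonzero, then $\Sys(\#_kM)\geq c_m\,k/\ln^3(1+k)$.
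\end{maintheorem}

A nonzero projective class has order two, and it can exist only if $m$ is odd and $G$ contains an involution. So Theorem \ref{th:sums} gives the exact order of growth for all essential manifolds of even dimension, all aspherical manifolds, and all lens spaces other than $\R P^m$. For $\R P^m$ a gap of one logarithm remains, which we have not been able to close.

Multiple classes and connected sums thus grow at different rates. Both rates are special cases of one formula. Let $G^{*k}$ be the free product of $k$ copies of $G$, and let $\a^{*k}\in H_m(G^{*k},\Z)$ be the sum of the $k$ copies of $\a$. Set
$$
\Phi(j,k)=\frac{jk}{\ln^2(1+jk)\,\ln^{m-2}(1+j)}.
$$

\begin{maintheorem}\label{th:two}
For every $\a\in H_m(G,\Z)$ and all integers $j,k\geq1$,
$$
\Sys(G^{*k},j\,\a^{*k})\leq C(G,\a)\,\Phi(j,k).
$$
If $\|\a\|_\Delta>0$, then also $\Sys(G^{*k},j\,\a^{*k})\geq c(G,\a)\,\Phi(j,k)$ with $c(G,\a)>0$.
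\end{maintheorem}

The case $k=1$ consists of the results of Babenko--Sabourau and Gromov quoted above.

Our methods also give bounds whose constants depend only on the dimension. The {\it integral norm} $\|\a\|_\Z$ is the least $\ell^1$-norm of an integral singular cycle representing $\a$. Up to a bounded factor, it is Gromov's simplicial height.

\begin{maintheorem}\label{th:norm}
Every nonzero class $\a\in H_m(G,\Z)$ satisfies
$$
c_m\,\frac{\|\a\|_\Z}{\ln^m(1+\|\a\|_\Z)}\leq\Sys(G,\a)\leq C_m\,\frac{\|\a\|_\Z}{\ln^2(1+\|\a\|_\Z)}.
$$
\end{maintheorem}

Both sides are optimal up to the constants. The left one is attained by the multiples of a class of positive simplicial volume, and the right one by the manifolds $\#_k\T^m$. In Gromov's lower bound \cite[6.4.C]{Gro83}, \cite[3.C]{Gro96} the denominator is $\exp(C\sqrt{\ln\|\a\|_\Z})$. Theorem \ref{th:norm} determines $\Sys(G,k\a)$ from $\|k\a\|_\Z$ up to a logarithmic factor, even when $\|\a\|_\Delta=0$.

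Lifting a triangulation gives the following consequence. For cyclic coverings, whose study was proposed in \cite{Gro96}, the bound of \cite{BB15} is $O(k/\ln k)$.

\begin{corollary*}
Every connected $k$-sheeted covering $M_k$ of an $m$-manifold $M$ satisfies $\Sys(M_k)\leq C(M)\,k/\ln^2(1+k)$.
\end{corollary*}

This order is attained by the cyclic coverings $(\#_k\T^m)\#(S^1\times S^{m-1})$ of $\T^m\#(S^1\times S^{m-1})$.

The upper bounds are proved in section \ref{sec:upper}. As in \cite{BB05,BB15}, we empty the cubes of a cubical decomposition and connect the holes by thin sleeves in a pattern of large girth. The new point is to connect them through flat tori which are almost filled by a slightly rotated lattice of cubes. Volume then remains only near codimension two. The lower bounds are proved in sections \ref{sec:filtration} and \ref{sec:free}. There we show that each free factor needs its own share of a codimension two stratum.

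We will use that $\Sys$ does not increase under homomorphisms and that $\Sys(G,\a+\b)\leq\Sys(G,\a)+\Sys(G,\b)$; see \cite{BB15}. By approximation, all metrics may be taken piecewise flat. Finally, $\ln(1+\lambda t)\leq(1+\log_2\lambda)\ln(1+t)$ for $\lambda,t\geq1$. Hence each function $t/\ln^q(1+t)$ is increasing on $[1,\infty)$ up to a bounded factor, and
\begin{equation}\label{eq:Phi}
\frac{j'}{j}\,\Phi(j,k)\leq\Phi(j',k)\leq C_m\sqrt{\frac{j'}{j}}\;\Phi(j,k)\qquad\text{for }1\leq j'\leq j.
\end{equation}

\section{Upper bounds for the systolic volume}\label{sec:upper}

The {\it mass} of a simplicial chain $\sum n_\sigma\sigma$ is $\sum|n_\sigma|\vol(\sigma)$. The next lemma allows us to work with cycles in place of pseudomanifolds.

\begin{lemma}\label{lem:mass}
Let $W$ be a compact piecewise flat polyhedron, and let $f:W\to K(G,1)$ kill all loops of length $<\ell$. Every integral simplicial $m$-cycle $z$ of $W$ satisfies $\Sys(G,f_*[z])\leq\ell^{-m}\operatorname{mass}(z)$.
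\end{lemma}

\begin{proof}
Take $|n_\sigma|$ copies of each simplex $\sigma$ and glue cancelling facets in pairs. After subdivision this is a disjoint union of oriented pseudomanifolds of total volume $\operatorname{mass}(z)$. Its map to $W$ preserves lengths. Now apply subadditivity to the components.
\end{proof}

\subsection{Folded cycles}
Set $I=[0,1]^m$.

\begin{definition}
Consider a set $A$ of $N$ indices, a sign $\e:A\to\{\pm1\}$, and for each facet $F$ of $I$ a sign-reversing involution $\iota_F$ of $A$. The associated folded cycle of size $N$ is the quotient $Y$ of $A\times I$ by the relations $(\alpha,x)\sim(\iota_F\alpha,x)$ for $x\in F$. It carries the Euclidean metric of the cubes and the cycle $[Y]=\sum\e(\alpha)\,(\{\alpha\}\times I)$.

We write $D_q(Y)$ for the largest size of an orbit of a group generated by the involutions of at most $q$ facets with a common point.
\end{definition}

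Every loop of length $<2$ in a folded cycle is contractible. Indeed, its projection to $I$ cannot meet two opposite facets. So the facets it meets have a common vertex, and we contract linearly towards this vertex.

\begin{example}\label{ex:bary}
Let $P$ be the barycentric subdivision of an oriented pseudomanifold, and let $A$ be its set of $m$-simplices. The natural order of the vertices identifies each of them with $\Delta=\{x\in\R_+^m\mid\sum x_i\leq1\}$. Let $\e$ compare the orientations. The radial homeomorphism $I\to\Delta$ sends each facet $F$ into a facet of $\Delta$, and we let $\iota_F$ be adjacency across that facet. This gives a folded cycle $Y$ and a Lipschitz map $Y\to P$ sending $[Y]$ to $[P]$. Moreover $D_2(Y)$ is at most the largest number of $m$-simplices sharing an $(m-2)$-simplex, and $D_m(Y)$ is at most the largest number sharing a vertex.
\end{example}

\begin{lemma}\label{lem:folded}
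Every nonzero class $\a\in H_m(G,\Z)$ is represented by a folded cycle $Y$ of size at most $C_m\|\a\|_\Z$ with $D_2(Y)\leq C_m$.
\end{lemma}

\begin{proof}
Glue in pairs the cancelling facets of a minimal singular cycle, and subdivide barycentrically twice. We obtain a disjoint union $P$ of pseudomanifolds with at most $C_m\|\a\|_\Z$ simplices, in which the link of each $(m-2)$-simplex $\tau$ is a circle. The barycentric subdivision of $P$ is the union of the joins $(\partial\tau)'*D_\tau$. Here $D_\tau$ is the dual disc of $\tau$ and $(\partial\tau)'$ is its subdivided boundary. These joins have disjoint interiors.

Retriangulate each polygon $D_\tau$ by a zigzag of diagonals, without interior vertex, so that each vertex lies in at most three triangles. A vertex of $D_\tau$ is the barycentre of a simplex of dimension at least $m-1$, so it belongs to at most $\binom{m+1}{2}$ dual discs. It therefore lies in a bounded number of $m$-simplices of the new decomposition. Since $\dim\partial\tau=m-3$, every new $(m-2)$-simplex has such a vertex, and so lies in a bounded number of $m$-simplices. This remains true after a barycentric subdivision, and Example \ref{ex:bary} applies.
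\end{proof}

All our upper bounds follow from the next statement.

\begin{proposition}\label{prop:main}
Let $Y$ be a folded cycle of size $N\geq2$, let $\ell\geq1$, and let $f:Y\to K(G,1)$ kill all loops of length $<2\ell$. Assume that
$$
\text{{\rm(a)} $\ell=1$ and $D_2(Y)\leq D$,}\qquad\text{or}\qquad\text{{\rm(b)} $D_m(Y)\leq D$.}
$$
Then
$$
\Sys(G,f_*[Y])\leq C(m,D)\,\frac{N}{\ell^{m-2}\ln^2N}.
$$
\end{proposition}

The proof takes the next two subsections, in which constants depend only on $m$ and $D$.

\subsection{Tiles, tori and sleeves}
Fix an integer $n\geq10$ and set $\delta=1/n$. For $x\in I$, let $d_1(x)\leq d_2(x)\leq d_3(x)$ be the three smallest of the numbers $\min(x_i,1-x_i)$. The set
$$
Q=\{x\in I\mid d_1(x)+d_2(x)\geq4\delta\}
$$
is a convex polytope on which $d_2\geq2\delta$, and $\vol(I\setminus Q)\leq C\delta^2$. The sets $\{\alpha\}\times Q\subset Y$ are called {\it tiles}.

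In case (a) we replace the metric of $Y$ by $dx^2+d\psi^2$, where
$$
\psi=\min(1,\max(0,2-d_3/\delta)).
$$
This does not decrease lengths and leaves the tiles unchanged. In each cube it multiplies the volume element by at most $1+1/\delta$, on a set of volume at most $C\delta^3$. So in both cases the complement of the tiles has volume at most $CN\delta^2$.

\begin{lemma}\label{lem:Y}
The paths in $Y$ of length $\leq s$ and $<\ell$ which start in a given tile reach at most $C^{1+s/\delta}$ tiles.
\end{lemma}

\begin{proof}
Cut such a path into at most $1+s/\delta$ pieces of length at most $\delta$. The facets of $I$ met by one piece have a common point. In case (a) we have $\psi<1$, hence $d_3>\delta$, along the path, so a piece meets at most two facets. In both cases, all cubes met by a piece lie in one orbit, of size at most $D$, of one of boundedly many groups.
\end{proof}

Let $B$ be the antisymmetric $m\times m$ matrix with all entries above the diagonal equal to $1$. For $\e=\pm1$ consider the lattice
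$$
\Lambda_\e=(\mathrm{Id}+\e\delta B)\,\Z^m.
$$
If $u=(\mathrm{Id}+\e\delta B)w$ with $w\in\Z^m\setminus\{0\}$, then
$$
\|u\|_\infty\|w\|_1\geq\langle u,w\rangle=\|w\|_2^2\geq\|w\|_1.
$$
So $\|u\|_\infty\geq1$, and the cubes $I+u$ with $u\in\Lambda_\e$ have disjoint interiors. In the plane, this is the Pythagorean tiling with its small squares removed.

The flat torus $T_\e=\R^m/2m\Lambda_\e$ contains $R=(2m)^m$ translates $Q+u$, which we call {\it slots}. Each slot is isometrically embedded, because $2m\geq2\operatorname{diam}Q$. As $B$ has trace zero,
$$
\det(\mathrm{Id}+\e\delta B)=1+O(\delta^2).
$$
Hence the complement of the slots has volume at most $C\delta^2$.

A {\it system} is a finite family of copies of $T_{+1}$ and $T_{-1}$, together with an injection of the set of all their slots into $A$, such that the slots of a copy of $T_\e$ receive indices of sign $\e$. Given a system, join each slot to the tile with the same index by a {\it sleeve} $Q\times[0,\delta^2]$, and call $W$ the resulting polyhedron. Since $Q$ is contractible, $f$ extends to a map on $W$ which is constant on the tori.

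Add to $[Y]$ the boundary of each sleeve, oriented so as to cancel its tile. Then subtract $\e[T_\e]$ for each torus, which cancels the slots. The resulting cycle $z$ satisfies $f_*[z]=f_*[Y]$ and
\begin{equation}\label{eq:mass}
\operatorname{mass}(z)\leq CN\delta^2+\#\{\text{indices not used by the system}\}.
\end{equation}

It remains to choose a system which uses almost all indices and keeps the systole large. A pair $(\alpha,x)\in A\times Q$ names a point of a tile and, if $\alpha$ is used, a point of a slot. A {\it $Y$-move} from $(\alpha,x)$ to $(\alpha',x')$ is a path in $Y$ between the corresponding points, and a {\it $T$-move} is such a path in a torus. The move is {\it proper} if $\alpha\neq\alpha'$. Since tiles touch each other, and so do slots, a proper move may have length zero.

\begin{definition}
An itinerary is a finite sequence of proper moves of alternating types, each starting at the pair where the previous one ends. Its length is the sum of the lengths of its moves. A system is sparse if no itinerary of length $<\ell$ which contains a $T$-move starts and ends with the same index.
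\end{definition}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:sys}
If the system is sparse, then $f$ kills all loops of $W$ of length $<\ell$.
\end{lemma}

\begin{proof}
We may take the loop piecewise linear. If it meets no tile, then it lies in $Y$ or is homotopic into a torus, and so it is killed. Otherwise base it in a tile. Replace each passage in a sleeve by its projection to the end where it starts, followed if necessary by a vertical segment. The loop becomes a sequence of moves of alternating types and total length $<\ell$, linked by vertical segments. The first and last moves are $Y$-moves, possibly constant.

Suppose that some other move goes from $(\alpha,x)$ to $(\alpha,x')$. Replace it by the segment $[x,x']\subset Q$, which is not longer. The image of the loop in $G$ is unchanged, because $f$ kills the loops of length $<2\ell$ in $Y$ and all loops in the tori. Now push the segment across the sleeve and merge it with the two neighbouring moves.

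After finitely many steps all moves are proper, except perhaps the first and the last. If a $T$-move remained, then dropping the improper end moves would give an itinerary which sparseness forbids. So we are left with a loop of length $<\ell$ in $Y$, and this loop is killed.
\end{proof}

The next lemma is where the rotation of the lattice is used.

\begin{lemma}\label{lem:growth}
There is a constant $C_0$ such that, for every system, the itineraries of length $<\ell$ with a given initial index have at most $e^{C_0n\ell}$ final indices.
\end{lemma}

\begin{proof}
Call a proper move from $(\alpha,x)$ to $(\alpha',x')$ of length $s$ {\it short} if $s<d_2(x)/4$, and {\it long} otherwise. A long move has length at least $\delta/2$.

Consider a short move. It meets the boundary of its initial cube, so $d_1(x)\leq s$. Hence there is a unique facet $F$ nearest to $x$. Let $o\,e_p$ be its outer normal, where $o=\pm1$ and $e_p$ is a coordinate vector.
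\begin{itemize}
\item A short $Y$-move meets no other facet. So $\alpha'=\iota_F\alpha$ and $|x'-x|\leq s$, and the facet nearest to $x'$ is again $F$.
\item For a short $T$-move, set $u=o\,(e_p+\e(\alpha)\delta Be_p)$. The cube $I+u$ lies across $F$ and is shifted by $\pm\delta$ in each other coordinate. Since $\delta\leq d_2(x)/2$, these other coordinates stay at distance $>d_2(x)/4$ from $\{0,1\}$ in both cubes along the move. So the move stays in the interior of $I\cup(I+u)$. Thus $\alpha'$ is the index of the slot $Q+u$, we have $|x'-(x-u)|\leq s$, and the facet nearest to $x'$ is the one opposite to $F$.
\end{itemize}

A {\it run} is a sequence of consecutive short moves of an itinerary. The direction $p$ is constant along a run. Its successive indices are determined by the initial index, the initial facet and the type of the first move. Each move reverses the product $o\,\e(\alpha)$, so this product has the same value $\kappa$ at the start of all the $T$-moves of the run. Therefore the shifts add up: if a run from $x$ to $x'$ has length $r$ and contains $t$ moves of type $T$, then
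\begin{equation}\label{eq:drift}
|x'_i-x_i+\kappa\,t\,\delta B_{ip}|\leq r\qquad\text{for all }i\neq p.
\end{equation}
Here $B_{ip}=\pm1$. In particular $t\leq n(1+r)$.

Cut an itinerary into {\it blocks} followed by a final run. A block is a run followed by one long move, and runs may be empty. Give a block of length $b$ the weight $w=\lceil b/\delta\rceil$. Since $b\geq\delta/2$, we have $1\leq w\leq2b/\delta$, so the total weight is at most $2n\ell$. Partition $I$ into $n^m$ cubes of side $\delta$. The {\it coarse position} of $(\alpha,x)$ consists of $\alpha$ and the small cube containing $x$.

We claim that the blocks of weight $w$ with a given initial coarse position have at most $C^w$ final coarse positions. There are at most $4m$ choices for the initial facet and the type of the first move. The long move starts at a point $x'$ with $d_2(x')\leq4w\delta$. So if the run is nonempty, some coordinate $x'_i$ with $i\neq p$ is within $4w\delta$ of $0$ or $1$. By \eqref{eq:drift} this leaves at most $Cw$ values for $t$, and hence for the number of moves in the run. This number determines the final index of the run, and it determines $x'$ up to an error $Cw\delta$. The long move then has at most $C^w$ final indices, by Lemma \ref{lem:Y} or because a torus has $R$ slots. Given its final index, its endpoint is known up to an error $Cw\delta$. The claim follows.

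There are at most $2^{2n\ell}$ sequences of positive weights with sum at most $2n\ell$. Each gives at most $C^{2n\ell}$ coarse positions at the end of the last block. The final run multiplies the number of possible indices by at most $Cn\ell$.
\end{proof}

We conclude with a greedy argument in the spirit of Erd\H{o}s and Sachs \cite{ES63}.

\begin{lemma}\label{lem:greedy}
Some sparse system leaves at most $2Re^{2C_0n\ell}$ indices unused.
\end{lemma}

\begin{proof}
The empty system is sparse. Take a sparse system with as many tori as possible. Call two indices {\it close} if they are equal or joined by an itinerary of length $<\ell$ in this system. Suppose that more than $Re^{2C_0n\ell}$ unused indices have the same sign $\e$. By Lemma \ref{lem:growth} we can select $R$ of them so that no index is close to two selected ones. Attach a new copy of $T_\e$ to the selected indices.

By maximality, the new system has an itinerary of length $<\ell$ from some index $\beta$ to itself with a move in the new torus. If there is exactly one such move, then $\beta$ is close to both of its end indices, which is impossible. So there are at least two such moves. The part between two successive ones is a nonempty itinerary of the old system whose end indices are selected. These indices are close, hence equal. This part is therefore not a single proper $Y$-move, so it contains a $T$-move. This contradicts the sparseness of the old system.
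\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Set $n=\lfloor\ln N/(4C_0\ell)\rfloor$. If $n<10$, then $\ln N\leq40C_0\ell$, and the bound $\Sys(G,f_*[Y])\leq N/\ell^m$ of Lemma \ref{lem:mass} suffices. Otherwise \eqref{eq:mass} and Lemmas \ref{lem:mass}, \ref{lem:sys} and \ref{lem:greedy} give
$$
\Sys(G,f_*[Y])\leq\frac1{\ell^m}\Big(\frac{CN}{n^2}+2R\sqrt N\Big)\leq C\,\frac{N}{\ell^{m-2}\ln^2N}.
$$
\end{proof}

\subsection{Upper bounds for connected sums and multiple classes}
Lemma \ref{lem:folded} and case (a) of Proposition \ref{prop:main} give the upper bound of Theorem \ref{th:norm}. Since $\|\a^{*k}\|_\Z\leq k\|\a\|_\Z$, we deduce
\begin{equation}\label{eq:j=1}
\Sys(G^{*k},\a^{*k})\leq C(G,\a)\,\Phi(1,k).
\end{equation}
This is the upper bound of Theorem \ref{th:sums}.

For Theorem \ref{th:two} we start, as Babenko and Sabourau do in \cite{BS}, from congruence coverings of Gaifullin's manifolds. Constants may now depend on $(G,\a)$. By \cite[Sections 2 and 3]{Gai13}, some multiple $h\a$ with $h\geq1$ is represented by an aspherical triangulated manifold $M$ whose fundamental group lies in a finitely generated right-angled Coxeter group. So $\pi_1M$ is an infinite subgroup of some $GL_d(\Z)$.

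Let $M_r$ be the covering of $M$ defined by the kernel of reduction modulo $2^r$, and let $j_r$ be its degree. Then $j_0=1$, the ratio $j_{r+1}/j_r$ is an integer at most $2^{d^2}$, and $j_r\to\infty$. Let $Y_r$ be the folded cycle obtained from the lifted triangulation by Example \ref{ex:bary}. Its size is proportional to $j_r$, and $D_m(Y_r)$ is bounded.

A nontrivial element of $\pi_1M_r$ has an entry of absolute value at least $2^r-1$, while entries grow at most exponentially with word length. So a loop of $Y_r$ which is not killed in $G$ has length at least $2\ell_r$, where $\ell_r=\max(1,cr)\geq c'\ln(1+j_r)$. Map $k$ disjoint copies of $Y_r$ to $K(G^{*k},1)$ through the $k$ factors. Case (b) of Proposition \ref{prop:main} gives
$$
\Sys(G^{*k},hj_r\,\a^{*k})\leq C\,\Phi(j_r,k).
$$

Write $j=b+h\sum_rb_rj_r$ with $0\leq b<h$ and $0\leq b_r<j_{r+1}/j_r$. The numbers $j_r$ with $b_r\neq0$ are at most $j$, and each is at least twice the previous one. By subadditivity, \eqref{eq:j=1} and \eqref{eq:Phi},
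$$
\Sys(G^{*k},j\,\a^{*k})\leq C\Big(1+\sum_{b_r\neq0}\sqrt{j_r/j}\Big)\Phi(j,k)\leq C'\,\Phi(j,k).
$$
This is the upper bound of Theorem \ref{th:two}.

\section{Separating filtrations and the integral norm}\label{sec:filtration}

This section uses the almost minimal separating sets of Papasoglu \cite{Pap20} and Alpert's count of the simplices they produce \cite{Alp25}. We combine them with the ball-growing argument of graph partitioning \cite{Awe85}. From now on constants depend only on $m$. Let $f:X\to K(G,1)$ be a geometric cycle with a piecewise flat metric such that $\sys_f=1$. Let $\tX\to X$ be the principal $G$-covering induced by $f$.

\subsection{Almost minimal filtrations}

\begin{definition}
Let $P\subset X$ be a compact triangulated subpolyhedron of dimension at most $d$. A separator of $P$ is a compact subpolyhedron $P'\subset P$ such that
\begin{enumerate}
\item $\dim(P'\cap\sigma)<\dim\sigma$ for every simplex $\sigma$ of $P$;
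\item every component of $P\setminus P'$ has diameter at most $1/4$ in $X$.
\end{enumerate}
An $\e$-filtration of $P$ is a sequence $P=P_d\supset\dots\supset P_0\supset P_{-1}=\emptyset$ in which each $P_e$ with $0\leq e<d$ is a separator of $P_{e+1}$ whose $e$-volume is within $\e$ of the infimum. Here $P_e$ is triangulated so that each of its simplices lies linearly in a simplex of $P_{e+1}$.
\end{definition}

The boundaries of the dual cells of a fine subdivision form a separator, so $\e$-filtrations exist for every $\e>0$. We write $U_r(E)$ for the closed $r$-neighbourhood of $E$ in $X$.

\begin{lemma}\label{lem:volume}
Let $(P_e)$ be an $\e$-filtration, $E\subset X$ a finite nonempty set, $0\leq q\leq d$ and $r\in\{1/40,1/20\}$. Then
$$
\vol_{d-q}\big(P_{d-q}\cap U_r(E)\big)\leq C\ln^q(1+|E|)\,\Big(\vol_d\big(P\cap U_{2r}(E)\big)+\e\Big).
$$
\end{lemma}

\begin{proof}
We may assume $q\geq1$. Let $\nu$ be the $(d-q)$-volume measure of $P_{d-q}$. Set $L=\lfloor\log_2|E|\rfloor+1$ and $\eta=r/L$. Start with $O=U_r(E)$ and repeat the following step while $\nu(O)>0$. Choose $y\in E$ with $\nu(O\cap U_r(y))\geq\nu(O)/|E|$. Since $2^L>|E|$, some integer $0\leq t<L$ satisfies
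$$
\nu\big(O\cap U_{r+(t+1)\eta}(y)\big)\leq2\,\nu\big(O\cap U_{r+t\eta}(y)\big).
$$
Keep the set $O\cap U_{r+t\eta}(y)$ and remove the larger ball from $O$. No point $y$ is chosen twice, so the process stops. The kept sets have diameter at most $4r$ and are at least $\eta$ apart. Their union $H\subset U_r(E)$ satisfies $\nu(H)\geq\nu(U_r(E))/2$.

Set $\theta=\eta/(3q)$ and $H_s=U_{s\theta}(H)$ for $0\leq s\leq q$. Then $H_q\subset U_{2r}(E)$, and every connected subset of $H_q$ has diameter at most $5r\leq1/4$. Since $1\leq1/\theta\leq C\ln(1+|E|)$, it suffices to prove, for $0\leq s<q$ and $e=d-q+s$, that
\begin{equation}\label{eq:coarea}
\vol_e(P_e\cap H_s)\leq\frac2\theta\vol_{e+1}(P_{e+1}\cap H_{s+1})+2\e.
\end{equation}

Interpolate the $1$-Lipschitz function $\min(\theta,\operatorname{dist}(\cdot,H_s))$ linearly on finer and finer subdivisions of $P_{e+1}$ whose simplices have bounded shape. The interpolants converge uniformly, and their gradients converge boundedly almost everywhere. We thus get a piecewise linear function $u$, within $\theta/4$ of the given one, with
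$$
\int_{P_{e+1}}|\nabla u|\leq\vol_{e+1}(P_{e+1}\cap H_{s+1})+\e\theta/2.
$$
By the coarea formula, some $t\in(\theta/4,3\theta/4)$ which is not the value of $u$ at a vertex satisfies
$$
\vol_e\{u=t\}\leq\frac2\theta\vol_{e+1}(P_{e+1}\cap H_{s+1})+\e.
$$
The set $\{u<t\}$ contains $P_{e+1}\cap H_s$ and lies in $H_{s+1}$. Hence $(P_e\cap\{u\geq t\})\cup\{u=t\}$ is a separator of $P_{e+1}$. Comparing its volume with that of $P_e$ gives \eqref{eq:coarea}.
\end{proof}

\subsection{Strata and flags}\label{sub:strata}
A {\it stratum of level $e$} is a component of the preimage of $P_e\setminus P_{e-1}$ in $\tX$. The covering is trivial over balls of radius $<1/2$, so $G$ acts freely on the set of strata.

Triangulate $X$ so that all simplices of all the $P_e$ are subcomplexes. A {\it cell} is an open simplex of $X$ or $\tX$, and a {\it flag} is a sequence $c_0<c_1<\cdots$ of cells, each a proper face of the next. Along a flag over $P$ the level does not decrease, and two cells of the same level lie in the same stratum. A flag $c_0<\dots<c_d$ is {\it full} if $c_e$ has level $e$ for every $e$.

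By condition (1), the interior of an $e$-simplex of $P_e$ lies in the interior of an $(e+1)$-simplex of $P_{e+1}$. So near a point of an $e$-cell of $P_e$, the sequence $P_e\subset\dots\subset P_d$ looks like $\R^e\subset\dots\subset\R^d$. This has two consequences.
\begin{itemize}
\item A lift of such a cell lies in the closure of at most two strata of each level greater than $e$.
\item There are at most $2^d|P_0|$ full flags in $P$.
\end{itemize}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:norm}]
Let $X$ represent $\a$, let $V$ be its volume, and take a $V$-filtration $(X_e)$ of $X$. The complex of ordered tuples of strata is a free resolution of $\Z$ over $\Z G$, so its coinvariants compute $H_*(G,\Z)$. The flags $c_0<\dots<c_m$ are the simplices of the barycentric subdivision. Replacing each cell by its stratum therefore turns $[X]$ into a cycle representing $\a$.

A flag which is not full gives a tuple with two equal consecutive entries, which vanishes in the normalized complex. All faces of the remaining tuples are nondegenerate, so these tuples alone form a cycle representing $\a$. Thus $\|\a\|_\Z\leq2^m|X_0|$. Lemma \ref{lem:volume} with $E=X_0$ and $q=m$ gives $|X_0|\leq CV\ln^m(1+|X_0|)$, and the bound follows.
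\end{proof}

\section{Lower bounds for classes in a free product}\label{sec:free}

The lower bounds of Theorems \ref{th:sums} and \ref{th:two} follow from the next statement and \eqref{eq:Phi}.

\begin{theorem}\label{th:free}
Let $\Gamma=G_1*\dots*G_k$ and $\a=\a_1+\dots+\a_k$, where $\a_i\in H_m(G_i,\Z)$.
\begin{enumerate}
\item If no $\a_i$ is projective, then $\Sys(\Gamma,\a)\geq c_m\,k/\ln^2(1+k)$.
\item If $\|\a_i\|_\Delta\geq t>0$ for all $i$, then $\Sys(\Gamma,\a)\geq c_m\,\Phi(\lceil t\rceil,k)$.
\item If no $\a_i$ is zero, then $\Sys(\Gamma,\a)\geq c_m\,k/\ln^3(1+k)$.
\end{enumerate}
\end{theorem}

We assign cells to free factors by means of branch points in the Bass--Serre tree. The same device underlies additivity results for the complexity of presentations \cite{Del96} and for the simplicial volume \cite{BBFIPP14}.

\subsection{Sharing a stratum among the factors}
Let $(X,f)$ represent $\a$, with systole $1$ and volume $V$, and let $\tX$ be its $\Gamma$-covering. Set $\e=V/k$ and fix an $\e$-filtration $(X_e)$ of $X$. Take $q=2$ for statements (1) and (2), and $q=3$ for statement (3). Let $\Omega$ be the set of strata of level greater than $m-q$.

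The Bass--Serre tree has as vertices the elements $\gamma\in\Gamma$ and the cosets $\gamma G_i$, with an edge from $\gamma$ to each $\gamma G_i$. Choose an equivariant map $\Omega\to\Gamma$ and join each element of $\Omega$ to its image by a new edge. We obtain a $\Gamma$-tree $\Tree$ in which the elements of $\Omega$ are leaves. The vertices $\gamma G_i$ have {\it type} $i$, and all others have type $0$. The stabilizer of a vertex $v$ of positive type acts simply transitively on the components of $\Tree\setminus\{v\}$.

\begin{definition}
Let $v$ be a vertex of positive type and let $S\subset\Omega$ be finite.
\begin{itemize}
\item $S$ branches at $v$ if it meets at least three components of $\Tree\setminus\{v\}$.
\item $S$ reflects at $v$ if there are $\xi,\xi',\eta,\eta'\in S$ and an involution $s\in\Gamma$ fixing $v$, such that the segments $[\xi,\xi']$ and $s[\eta,\eta']$ avoid $v$ and intersect each other.
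\end{itemize}
We call $S$ singular at $v$ if it branches at $v$, or if $q=3$ and it reflects at $v$.
\end{definition}

A finite set containing a singular set is singular. A singular set meets at least two components of $\Tree\setminus\{v\}$.

\begin{lemma}\label{lem:types}
If $|S|\leq2q$, then the vertices at which $S$ is singular have a bounded number of types.
\end{lemma}

\begin{proof}
The subtree spanned by $S$ has at most $2q-2$ branch points. This settles the case $q=2$.

For reflections, fix $\xi,\xi',\eta,\eta'$. The vertex $v$ lies on the shortest segment $[\mu,\mu']$ from $[\xi,\xi']$ to $[\eta,\eta']$. Let $b$ be the length of this segment. After exchanging the two pairs if necessary, we may assume $\operatorname{dist}(v,\mu)\leq\operatorname{dist}(v,\mu')$. If $y\in[\xi,\xi']\cap s[\eta,\eta']$, then both $\mu$ and $s\mu'$ lie on $[v,y]$. So $s\mu'\in[\mu,y]$, and we may assume that $s\mu'\in[\mu,\xi]$. Then $s$ reverses the initial segment $[\mu',s\mu']$ of $[\mu',\xi]$. This initial segment has midpoint $v$ and length $n\in[b,2b]$.

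Let $w(0),w(1),\dots$ be the types of the vertices along $[\mu',\xi]$. Then $v$ has type $w(n/2)$, and $w(x)=w(n-x)$ for $0\leq x\leq n$. Consider the integers $n$ obtained in this way in one of the intervals $[b,3b/2]$ and $[3b/2,2b]$, and let $n_0$ be the least of them. For any other such $n$, the number $n-n_0\leq n_0/2$ is a period of the word $w(0)\cdots w(n_0)$. If a word has two periods whose sum is at most its length, then their greatest common divisor is also a period \cite{FW65}. So $n-n_0$ is a multiple of the least period. As $n/2\leq n_0$, the type $w(n/2)$ takes at most two values on each interval. Summing over the quadruples proves the lemma.
\end{proof}

For a cell $c$ of $\tX$ lying over $X_{m-q}$, let $S(c)\subset\Omega$ be the set of strata whose closure contains $c$. This set is finite and nonempty, and it can only grow when we pass to a face of $c$. By subsection \ref{sub:strata}, it has at most $2q$ elements if $\dim c=m-q$.

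Let $\tZ^i$ be the union of the cells $c$ over $X_{m-q}$ such that $S(c)$ is singular at the vertex $G_i$. This is a $G_i$-invariant subcomplex of $\tX$. Let $Z^i\subset X_{m-q}$ be its image. By Lemma \ref{lem:types}, each $(m-q)$-cell lies in a bounded number of the sets $Z^i$. Choose an $\e$-filtration $Z^i=Z^i_{m-q}\supset\dots\supset Z^i_0$ of each of them.

\begin{lemma}\label{lem:count}
Let $p\geq1$ be an integer such that $|Z^i_0|\geq p$ for all $i$. Then
$$
kp\leq C\,V\ln^q(1+kp)\,\ln^{m-q}(1+p).
$$
\end{lemma}

\begin{proof}
Choose a set $E_i\subset Z^i_0$ of $p$ points for each $i$, and let $U=U_{1/20}(\bigcup E_i)$. Lemma \ref{lem:volume}, applied to $Z^i$ and $E_i$ with $r=1/40$, gives
$$
p\leq C\ln^{m-q}(1+p)\,\big(\vol_{m-q}(Z^i\cap U)+\e\big).
$$
The bounded overlap of the $Z^i$ and the same lemma, applied to $X$ with $r=1/20$, give
$$
\sum_i\vol_{m-q}(Z^i\cap U)\leq C\vol_{m-q}(X_{m-q}\cap U)\leq C'\ln^q(1+kp)\,(V+\e).
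$$
Sum the first inequality over $i$ and use $k\e=V$.
\end{proof}

\subsection{A cycle representing one summand}
It remains to bound $|Z_0^i|$ from below. Fix $i$, write $G=G_i$, and let $v$ be the vertex $G_i$ of $\Tree$. The neighbours of $v$ are the elements of $G$. Let $\pi:\Omega\to G$ be the $G$-equivariant map giving the first step from $v$ towards a leaf. Let $\Omega'$ be the set of strata of the filtration of $Z^i$. Subdivide $X$ as in subsection \ref{sub:strata} for this filtration too; this does not change $\tZ^i$.

We define two labellings of the cells of $\tX$. If $c$ does not lie over $X_{m-q}$, let $\lambda(c)\in\Omega$ be its stratum. Otherwise choose $\lambda(c)\in S(c)$, equivariantly under $\Gamma$. Next, let $\lambda'(c)\in\Omega'$ be the stratum containing $c$ if $c\subset\tZ^i$, and let $\lambda'(c)=\lambda(c)$ otherwise. The labelling $\lambda'$ is $G$-equivariant.

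For a $G$-space $K$ write $H^G_*(K)=H_*(EG\times_GK,\Z)$. If $K$ is a simplicial complex on whose vertices $G$ acts freely, this is the homology of the coinvariants of its ordered chain complex. Let $\Sigma$ be the complex of all finite subsets of $\Omega\sqcup\Omega'$. Let $L$ be the subcomplex of those subsets of $\Omega$ on which $\pi$ is constant. The components of $L$ are contractible and $G$ permutes them simply transitively. Hence $H^G_m(K,L)=H^G_m(K)$ for every invariant subcomplex $K\supset L$. In particular $H^G_m(\Sigma,L)=H_m(G,\Z)$.

Consider the sum
$$
z=\sum\pm\big(\lambda'(c_0),\dots,\lambda'(c_m)\big)
$$
over the $G$-orbits of flags $c_0<\dots<c_m$ of $\tX$, with signs given by the orientation.

\begin{lemma}\label{lem:transfer}
Modulo $L$ the sum $z$ is finite, and it is a cycle representing $\a_i$.
\end{lemma}

\begin{proof}
For a tuple $\omega=(\omega_0,\dots,\omega_e)$ in $\Omega$ set $\tau(\omega)=\sum_{G\gamma\in G\backslash\Gamma}\gamma\omega$. The term $\gamma\omega$ lies in $L$ unless $\gamma^{-1}v$ belongs to the finite subtree spanned by $\omega$. So $\tau$ is a chain map which induces
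$$
H_m(\Gamma,\Z)=\bigoplus_lH_m(G_l,\Z)\longrightarrow H^G_m(\Sigma,L)=H_m(G,\Z).
$$
The summand $H_m(G_l,\Z)$ is represented by tuples in the $G_l$-orbit of a leaf attached to $1\in\Gamma$. The only vertex of positive type which such a tuple can span is $G_l$. Thus $\tau$ induces the projection to the $i$th summand, and the sum defined with $\lambda$ in place of $\lambda'$ represents $\a_i$.

Each set $S(c)$ spans a finite subtree, so $\tZ^i$ consists of finitely many $G$-orbits of cells. The two labellings agree outside $\tZ^i$. The usual prism homotopy between them is therefore finite modulo $L$, and the two sums are homologous.
\end{proof}

In a flag, the cells of $\tZ^i$ come first. Their labels form a set of strata of $\Omega'$ with distinct levels. Let $c$ be the first cell outside $\tZ^i$. If $c$ lies over $X_{m-q}$, then the labels from $c$ on belong to $S(c)$, which is not singular at $v$. Otherwise they form a set of strata of $\Omega$ with distinct levels.

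Let $K$ be the complex of the finite subsets of $\Omega$ which are not singular at $v$ or have distinct levels. Let $K'$ be the complex of the subsets of $\Omega'$ with distinct levels. We have just seen that $z$ lies in the join $K*K'$. Consequently
\begin{equation}\label{eq:image}
\a_i\in\operatorname{im}\big(H^G_m(K*K')\to H_m(G,\Z)\big).
\end{equation}
The action of $G$ on $K'$ is free. If $Z^i_0=\emptyset$, then only the levels $1,\dots,m-q$ occur in $\Omega'$, and $\dim K'\leq m-q-1$.

\subsection{Classes which are not projective}
Here $q=2$, and $\pi$ maps $K$ to the complete graph $K_G$ with vertex set $G$.

\begin{proof}[Proof of Theorem \ref{th:free}(1)]
Suppose that $Z^i_0=\emptyset$. By \eqref{eq:image}, the class $\a_i$ comes from $H^G_m(J)$, where $J=K_G*K'$ has dimension at most $m-1$. Let $J_0$ be the set of points of $J$ with nontrivial stabilizer. It consists of midpoints of edges of $K_G$, and their stabilizers have order two. As the action is free outside $J_0$,
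$$
H^G_m(J,J_0)=H_m(J/G,J_0/G)=0.
$$
So $\a_i$ comes from $H^G_m(J_0)$, which is a direct sum of groups $H_m(\Z_2,\Z)$. Then $\a_i$ is projective, contrary to the assumption. Hence Lemma \ref{lem:count} applies with $p=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:free}(2)]
Apply $\pi$ to the labels in $\Omega$, and antisymmetrize $z$ with real coefficients. Antisymmetrization preserves the homology class, does not increase the $\ell^1$-norm, and annihilates every tuple with a repeated entry.

A surviving tuple has at most two entries in $G$, so it has $m-1$ distinct entries in $\Omega'$. Thus $c_0<\dots<c_{m-2}$ lies in $\tZ^i$ and lifts one of the at most $2^{m-2}|Z^i_0|$ full flags of $Z^i$. Each of these has at most two $G$-orbits of lifts in $\tZ^i$, because a set of at most four leaves branches at two vertices at most. Finally, $c_{m-1}$ and $c_m$ must have different labels. So $c_{m-1}$ lies over $X_{m-1}$, which leaves at most four choices for these two cells. Therefore
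$$
t\leq\|\a_i\|_\Delta\leq2^{m+1}|Z^i_0|.
$$
We conclude by Lemma \ref{lem:count} with $p=\lceil t/2^{m+1}\rceil$, and by \eqref{eq:Phi}.
\end{proof}

\subsection{Projective classes}
Now $q=3$. We use the extra dimension to remove the fixed points of the involutions.

\begin{lemma}\label{lem:two}
There is an equivariant map from $K$ to the $2$-skeleton of $EG$.
\end{lemma}

\begin{proof}
The target is simply connected. The singular simplices of $K$ have dimension at most $2$ and trivial stabilizers. So it suffices to map the subcomplex of nonsingular sets equivariantly to some free $G$-complex of dimension at most $2$.

Start with the graph $K_G$. Whenever $g'g^{-1}$ is an involution, replace the edge $\{g,g'\}$ by a $2$-sphere with poles $g$ and $g'$. Write the points of this sphere as
$$
(g,g',t,u)=(g',g,1-t,-u),\qquad t\in[0,1],\ u\in S^1,
$$
where $t=0$ is the pole $g$. The group acts by translating $g$ and $g'$. This action is free, since $g'g^{-1}$ acts on its sphere as the antipodal map.

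Root the component of $\Tree\setminus\{v\}$ containing $1$ at this vertex, and order the children of each vertex. The leaves in $\pi^{-1}(1)$ are then ordered lexicographically, and those beyond a given edge form an interval. Choose an increasing injection $\theta$ of this countable set into $\R$. Set $\phi=(\theta,\theta^2)$ and extend $\phi$ affinely to simplices. If two finite subsets of $\pi^{-1}(1)$ span disjoint subtrees, then one of them lies in an interval which misses the other. Their images on the parabola then have disjoint convex hulls.

Let $S$ be a nonsingular set. If $\pi(S)$ is a vertex or an edge which has not been replaced, map the simplex $S$ by $\pi$. Otherwise $\pi(S)=\{g,g'\}$, where $g'g^{-1}$ is an involution. Write a point of the simplex as $(1-t)x+tx'$, with $x$ in the face over $g$ and $x'$ in the face over $g'$. Since $S$ does not reflect at $v$, the vector $\phi(g^{-1}x)-\phi(g'^{-1}x')$ is nonzero. Let $u$ be its direction, and send the point to $(g,g',t,u)$. These maps agree on common faces and are equivariant.
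\end{proof}

\begin{proof}[Proof of Theorem \ref{th:free}(3)]
If $Z^i_0=\emptyset$, then by Lemma \ref{lem:two} the join $K*K'$ maps equivariantly to a free $G$-complex of dimension at most $2+(m-4)+1=m-1$. By \eqref{eq:image} this forces $\a_i=0$. So Lemma \ref{lem:count} applies with $p=1$ and $q=3$.
\end{proof}

We end with the simplest case which Theorem \ref{th:sums} leaves undecided.

\begin{question}
The sequence $\Sys(\#_k\R P^3)$ lies between constant multiples of $k/\ln^3k$ and $k/\ln^2k$. Is $k/\ln^2k$ its true order?
\end{question}

\begin{thebibliography}{99}

\bibitem{Alp25} H.~Alpert, {\it Simplicial volume and 0-strata of separating filtrations}, J. Topol. Anal. 17 (2025); arXiv:2211.06362.

\bibitem{Awe85} B.~Awerbuch, {\it Complexity of network synchronization}, J. ACM 32 (1985), 804--823.

\bibitem{Bab06} I.~Babenko, {\it Topologie des systoles unidimensionnelles}, Enseign. Math. 52 (2006), 109--142.

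\bibitem{BB05} I.~Babenko and F.~Balacheff, {\it G\'eom\'etrie systolique des sommes connexes et des rev\^etements cycliques}, Math. Ann. 333 (2005), 157--180.

\bibitem{BB15} I.~Babenko and F.~Balacheff, {\it Systolic volume of homology classes}, Algebr. Geom. Topol. 15 (2015), 733--767; arXiv:1009.2835.

\bibitem{BS} I.~Babenko and S.~Sabourau, {\it Volume entropy semi-norm and systolic volume semi-norm}, J. Eur. Math. Soc., doi:10.4171/JEMS/1370; arXiv:1909.10803.

\bibitem{Bru08} M.~Brunnbauer, {\it Homological invariance for asymptotic invariants and systolic inequalities}, Geom. Funct. Anal. 18 (2008), 1087--1117.

\bibitem{BBFIPP14} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini and M.~B.~Pozzetti, {\it Isometric embeddings in bounded cohomology}, J. Topol. Anal. 6 (2014), 1--25.

\bibitem{BS94} P.~Buser and P.~Sarnak, {\it On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994), 27--56.

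\bibitem{Del96} T.~Delzant, {\it D\'ecomposition d'un groupe en produit libre ou somme amalgam\'ee}, J. Reine Angew. Math. 470 (1996), 153--180.

\bibitem{ES63} P.~Erd\H{o}s and H.~Sachs, {\it Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe 12 (1963), 251--257.

\bibitem{FW65} N.~J.~Fine and H.~S.~Wilf, {\it Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965), 109--114.

\bibitem{Gai13} A.~Gaifullin, {\it Universal realisators for homology classes}, Geom. Topol. 17 (2013), 1745--1772; arXiv:1201.4823.

\bibitem{Gro83} M.~Gromov, {\it Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem{Gro96} M.~Gromov, {\it Systoles and intersystolic inequalities}, S\'emin. Congr. 1, Soc. Math. France, 1996, 291--362.

\bibitem{Pap20} P.~Papasoglu, {\it Uryson width and volume}, Geom. Funct. Anal. 30 (2020), 574--587.

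\bibitem{Sab07} S.~Sabourau, {\it Systolic volume of hyperbolic manifolds and connected sums of manifolds}, Geom. Dedicata 127 (2007), 7--18.

\end{thebibliography}

\end{document}
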